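\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Domains with a Schauder theory for the Stokes equations]{A characterisation of the domains with a Schauder theory for the Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a necessary and sufficient condition on a bounded Lipschitz domain for maximal regularity of the steady no-slip Stokes system in a given Campanato space, such as $\mathrm{BMO}$ or $C^{0,\alpha}$. For $C^1$-domains, and more generally for asymptotically flat ones, the condition is purely geometric. It yields a sufficient condition of Zygmund type with the best possible constant. We also prove that the $\mathrm{BMO}$-estimate holds in every bounded convex domain, in every dimension, and that the velocity gradient is bounded there for Dini forcings.
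\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^n$, $n\geq2$, be a bounded domain and let $F:\Omega\to\R^{n\times n}$. This paper is about the Stokes system
\begin{equation}\label{stokes}
\Delta u-\nabla\pi=-\Div F,\qquad \Div u=0,\qquad u|_{\partial\Omega}=0,
\end{equation}
and the maximal regularity estimate
\begin{equation}\label{aim}
[\nabla u]_\omega+[\pi]_\omega\lesssim[F]_\omega\qquad\text{for all }F\in\mathcal L^\omega(\Omega).
\end{equation}
Here $[\,\cdot\,]_\omega$ is the semi-norm of the Campanato space $\mathcal L^\omega(\Omega)$. The weights $\omega=1$ and $\omega(r)=r^\alpha$ give $\mathrm{BMO}$ and $C^{0,\alpha}$. We ask for which domains \eqref{aim} is true.

The theory in smooth domains is classical, see \cite{Ga,GM}. The best sufficient condition known to us is due to Breit \cite[Theorem 4.1]{Br}. It requires a $C^1$-boundary whose charts have gradients of sufficiently small semi-norm in $\mathcal L^\sigma$, where
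\begin{equation}\label{sigma}
\sigma(r):=\frac{\omega(r)}{\overline\omega(r)},\qquad\overline\omega(r):=\int_r^1\omega(s)\frac{\dd s}s .
\end{equation}
Smallness is not needed if $\omega$ is a Dini weight, that is, if $\overline\omega(0)<\infty$ \cite[Theorem 4.2]{Br}. These hypotheses originate in the work of Breit, Cianchi, Diening and Schwarzacher \cite{BCDS} on the $p$-Laplace system. A planar example for the Laplacian given there shows that, for non-Dini weights, smallness cannot simply be dropped. Related results are the $\mathrm{BMO}$-estimates for elliptic equations in \cite{DYY}, the Stokes theory in $C^{1,\mathrm{Dini}}$-domains in \cite{CD}, and the Besov theory in \cite{BG}. None of them decides whether \eqref{aim} holds in a given domain outside the respective class.

Our aim is a condition which does. Let $\beta(x,r)$ be the relative distance of $\partial\Omega\cap\overline B_r(x)$ from the best hyperplane through $x$. Theorem \ref{thm:lip} states that a Lipschitz domain satisfies \eqref{aim} \emph{if and only if}
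\begin{equation}\label{crit}
\sup_{x\in\partial\Omega,\ 0<r<R}\ \frac{\beta(x,r)}{\omega(r)}\int_r^R\Gamma_x(r,s)\,\omega(s)\frac{\dd s}s<\infty .
\end{equation}
Here $\Gamma_x(r,s)$ is the largest factor by which the quadratic mean of the gradient of a force-free flow can be multiplied in passing from $B_s(x)$ to $B_r(x)$. In this generality the criterion is not purely geometric: at a corner, $\Gamma_x$ contains the singular exponents of the corner. We make it explicit for two classes of domains.

The first class consists of the domains with $\sup_x\beta(x,r)\to0$ as $r\to0$, and includes all $C^1$-domains. For these, Theorem \ref{thm:flat} replaces $\Gamma_x$ by the norm of the propagator of a linear ordinary differential equation with the coefficient
\begin{equation}\label{M}
M(x,t):=I-\frac2{V_n}\int_{\{\xi\in\Sp:\ x+t\xi\in\Omega\}}\xi\otimes\xi\dd\xi ,
\end{equation}
where $\Sp$ is the unit sphere and $V_n$ the volume of the unit ball of $\R^n$. This is a geometric characterisation for every weight considered in \cite{Br}. It implies (Corollary \ref{cor:sharp}) that \eqref{aim} holds as soon as
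\begin{equation}\label{threshold}
\limsup_{r\to0}\ \sup_{x\in\partial\Omega}\frac{\beta(x,r)}{\sigma(r)}<\delta_n:=\frac{V_n}{2V_{n-1}}\qquad\Big(\delta_2=\frac\pi4,\quad\delta_3=\frac23\Big).
\end{equation}
For every non-Dini weight this becomes false if equality is allowed. Condition \eqref{threshold} is strictly weaker than the hypothesis of \cite[Theorem 4.1]{Br} already for $\mathrm{BMO}$, and it does not ask for a $C^1$-boundary.

The second class consists of the convex domains. Theorem \ref{thm:convex} shows that \emph{every} bounded convex domain satisfies \eqref{aim} in $\mathrm{BMO}$, and that $\nabla u$ is bounded there if $F\in\mathcal L^\omega$ with a Dini weight. Gradient bounds are known in convex polyhedra in $\R^3$, see \cite{MR}, and \cite{GS} treats the Neumann problem in convex domains. We know of no earlier proof of either statement for general convex domains in dimension $n\geq3$.

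The proofs do not flatten the boundary. We compare $u$, scale by scale, with a shear flow. Such comparisons over rough walls appear in \cite{HPZ}; here the error has to be linear in $\beta$. We then identify the linear part of the change of the shear between two scales. Describing boundary behaviour by a finite-dimensional dynamical system is an idea of Kozlov and Maz'ya \cite{KM}, see also \cite{MM}. In convex domains we use two more known ideas. One is the analysis of the Stokes operator pencil by Kozlov, Maz'ya and Schwab \cite{KMS} for $n=3$ (see \cite{DM} for the pencil in higher dimensions); we prove the version we need for all $n$. The other is to count non-conical scales by a monotone density, as in \cite{CN}.

\section{Preliminaries}

\subsection{Conventions}
The constants in $\lesssim$, $\approx$ and $O(\cdot)$ may depend on $n$, $\omega$, $\Omega$ and the radius $R$ fixed below. They do not depend on points, other radii or solutions. We put $\Omega_r(x):=\Omega\cap B_r(x)$ and $(\nabla u)_{ij}:=\partial_ju_i$, and we write $y=(y',y_n)$. Velocity fields are extended by zero outside $\Omega$. Once a boundary point $x$ is fixed, we move it to the origin and drop it from the notation.

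\subsection{Campanato spaces}
Throughout, $\omega:(0,\infty)\to(0,\infty)$ is non-decreasing and, as in \cite{Br}, there are $\alpha\in(0,1)$ and $c_\omega\geq1$ with
\begin{equation}\label{omega}
\omega(s)\leq c_\omega(s/r)^\alpha\omega(r)\qquad\text{for }r\leq s.
\end{equation}
We set
\[
\|g\|_{x,r}:=\Big(r^{-n}\int_{\Omega_r(x)}|g|^2\Big)^{1/2},\qquad\osc_{x,r}g:=\min_c\|g-c\|_{x,r},\qquad[g]_\omega:=\sup_{x\in\overline\Omega,\,r>0}\frac{\osc_{x,r}g}{\omega(r)},
\]
and $\mathcal L^\omega(\Omega):=\{g\in L^2(\Omega):[g]_\omega<\infty\}$. For $g\in C^1(\R^n)$ we have
\begin{equation}\label{bumps}
|g(y)|+|y||\nabla g(y)|\lesssim\omega(|y|)\ \text{ for all }y\ne0\qquad\Longrightarrow\qquad[g]_\omega\lesssim1 .
\end{equation}
Indeed, $|g(y)-g(z)|\lesssim\omega(|y-z|)$. This follows from the bound for $g$ if $|y-z|\geq|y|/2$, and from the bound for $\nabla g$ and \eqref{omega} otherwise.

Let $D$ be a John domain and suppose that $\osc_{z,\rho}g\leq K$ whenever $B_{2\rho}(z)\subset D$. Then, by \cite{St},
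\begin{equation}\label{staples}
\|g-(g)_D\|_{L^q(D)}\leq cK|D|^{1/q}\qquad(1\leq q<\infty),
\end{equation}
where $(g)_D$ is the mean value and $c$ depends on $n$, $q$ and the John constant.

\subsection{Description of domains}\label{sec:dom}
We always assume that $\Omega$ is a bounded \emph{weakly Lipschitz} domain. This means that each boundary point has a neighbourhood which some bi-Lipschitz map takes onto a ball, the part in $\Omega$ going onto a half ball. Lipschitz domains, and hence convex domains, are of this type. By compactness there are $R\in(0,\frac12)$ and $L=2^l\geq4$ such that the following holds for $x\in\partial\Omega$ and $r\leq R$.
\begin{itemize}
\item[(D1)] Both $\Omega$ and its complement fill a fixed fraction of $B_r\setminus B_{r/2}$.
\item[(D2)] There are uniformly bi-Lipschitz images $D$ of a half ball and $D'$ of a half annulus of fixed shape with $\Omega_{2r}\subset D\subset\Omega_{Lr}$ and $\Omega_{2r}\setminus B_r\subset D'\subset\Omega_{Lr}\setminus B_{r/L}$.
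\end{itemize}
Any smaller $R$ serves equally well. By (D1), Poincar\'e's inequality holds on balls and annuli centred at $x$ for functions vanishing outside $\Omega$. The sets $D$, $D'$ and $\Omega$ are John domains with uniform constants. Since the divergence equation is solvable in John domains \cite{ADM}, on each of them we have
\begin{equation}\label{necas}
\nabla p=\Div G\qquad\Longrightarrow\qquad\min_c\|p-c\|_{L^2}\lesssim\|G\|_{L^2}.
\end{equation}

We measure flatness by a centred version of Jones' numbers \cite{Jo},
\[
\beta(x,r):=\min_{|\mu|=1}\ \max_{y\in\partial\Omega\cap\overline B_r(x)}\frac{|(y-x)\cdot\mu|}r\in[0,1].
\]
The function $r\beta(x,r)$ is non-decreasing in $r$. The inner normal at scale $r$ is
\[
\nu(x,r):=\frac{m(x,r)}{|m(x,r)|},\qquad m(x,r):=r^{-n-1}\int_{\Omega_r(x)}(y-x)\dd y,
\]
with $\nu:=e_n$ if $m=0$. By (D1) there is $\beta_*>0$ such that, if $\beta(r)\leq\beta_*$, one of the two caps of $\overline B_r$ outside the optimal slab lies in $\Omega$ and the other in its complement. Orient the optimal $\mu$ towards the first cap. Comparison with a half ball gives $m=c_n\mu+O(\beta)$ with $c_n>0$, and $rm'=\int_{\{r\xi\in\Omega\}}\xi\dd\xi-(n+1)m=O(\beta)$. Hence, after decreasing $\beta_*$, we have for $\beta(r)\leq\beta_*$
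\begin{equation}\label{slab}
\{y\cdot\nu(r)>C\beta(r)r\}\cap\overline B_r\subset\Omega\cap\overline B_r\subset\{y\cdot\nu(r)\geq-C\beta(r)r\},\qquad|r\nu'(r)|\lesssim\beta(r),
\end{equation}
the last bound holding for almost every such $r$.

The integral of $\xi\otimes\xi$ over a hemisphere is $\frac12V_nI$. So for every half space $H$ with $0\in\partial H$ the matrix \eqref{M} satisfies
\begin{equation}\label{M2}
M(t)=\frac2{V_n}\int_\Sp(1_H-1_\Omega)(t\xi)\,\xi\otimes\xi\dd\xi,\qquad\text{and thus}\quad|M(t)|\lesssim\beta(t).
\end{equation}
Let $P(t)$ be the orthogonal projection onto $\nu(t)^\perp$. On an interval where $\beta\leq\beta_*$ we consider the equation
\begin{equation}\label{ode}
t\,a'=PMa-t(\nu'\cdot a)\,\nu .
\end{equation}
Its last term keeps $a\cdot\nu$ constant. We denote by $U_x(r,s):\nu(x,s)^\perp\to\nu(x,r)^\perp$ the map $a(s)\mapsto a(r)$, and by $|U_x(r,s)|$ its operator norm. Solutions with $a\perp\nu$ satisfy
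\begin{equation}\label{norm}
t\,(|a|^2)'=2\,a\cdot Ma .
\end{equation}

\subsection{Local solutions}
For $F\in\mathcal L^\omega(\Omega)$, problem \eqref{stokes} has a weak solution $(u,\pi)\in W^{1,2}_0\times L^2$, unique up to a constant in $\pi$, and $\|\nabla u\|_{L^2}\leq\min_c\|F-c\|_{L^2}\lesssim[F]_\omega$.

A \emph{local solution} in a ball $B$ with datum $G\in L^2$ is a solenoidal field $v\in W^{1,2}(B)$ which vanishes outside $\Omega$ and satisfies $\Delta v-\nabla p=-\Div G$ in $\Omega\cap B$ for some $p$. It is \emph{force-free} if $G=0$. By \eqref{necas}, $p$ is square integrable up to $\partial\Omega$ in smaller balls.

\begin{lemma}\label{lem:cacc}
Let $v$ be a local solution in $B_r(z)$, $r\leq R$, except that it need not be solenoidal. Then
\[
\|\nabla v\|_{z,r/2}\lesssim r^{-1}\|v\|_{z,r}+\|G\|_{z,r}+\|\Div v\|_{z,r}.
\]
\end{lemma}
\begin{proof}
Let $B_{2L\rho}(y)\subset B_r(z)$. By (D2) and \eqref{necas} we have $\osc_{y,\rho}p\lesssim\|\nabla v+G\|_{y,2L\rho}$. Testing with $\eta^2v$, where $\eta$ is a cut-off function in $B_\rho(y)$, we get for every $\kappa>0$
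\[
\int_{B_{\rho/2}(y)}|\nabla v|^2\leq\kappa\int_{B_{2L\rho}(y)}|\nabla v|^2+c_\kappa\int_{\Omega_r(z)}\big(\rho^{-2}|v|^2+|G|^2+|\Div v|^2\big).
\]
The first term on the right is removed by the usual covering argument \cite[Lemma 0.5]{GM}.
\end{proof}

If $u$ is a local solution in $B_r(x)$ with datum $F$, there is a force-free local solution $v$ in the same ball with
\begin{equation}\label{replace}
r^{-1}\|u-v\|_{x,r}+\|\nabla(u-v)\|_{x,r}\lesssim\osc_{x,r}F .
\end{equation}
To obtain it, subtract from $u$ its projection, with respect to the Dirichlet integral, onto the closure of the solenoidal fields in $C^\infty_c(\Omega_r(x))$.

We need three classical facts. First, a local solution with datum $F$ in $B_d(z)\subset\Omega$ obeys the interior estimate
\begin{equation}\label{interior}
\osc_{z,\rho}\nabla v+\osc_{z,\rho}p\lesssim(\rho/d)^\alpha d^{-1}\|v\|_{z,d}+\omega(\rho)[F]_\omega\qquad(\rho\leq d/2).
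\end{equation}
It follows by Campanato's iteration from \eqref{replace} and the interior smoothness of force-free solutions, see \cite{GM}.

Second, let $(h,q)$ be a force-free $W^{1,2}$-solution in the half ball $B_1^+$ with $h=0$ on the flat part of the boundary. Then it is smooth up to the flat part, and
\begin{equation}\label{half}
\|h\|_{C^2(B^+_{1/2})}+\min_c\|q-c\|_{L^\infty(B^+_{1/2})}\lesssim\|h\|_{L^2(B_1^+)},
\end{equation}
see \cite{Ka}, or \cite[Section IV.5]{Ga} together with Lemma \ref{lem:cacc}.

Third, each $g\in W^{1/2,2}(\R^{n-1})$ is the trace of a force-free solution $\mathcal Pg$ in $\{y_n>0\}$ with $\nabla\mathcal Pg\in L^2$ and
\begin{equation}\label{poisson}
\sup_{t>0}\|\mathcal Pg(\cdot,t)\|_{L^2(\R^{n-1})}\lesssim\|g\|_{L^2(\R^{n-1})}.
\end{equation}
It is given by convolution with the kernel $\frac2{V_n}y_n|y|^{-n-2}\,y\otimes y$, see \cite[Section IV.3]{Ga}.

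\section{The Stokes equations near a boundary point}

Fix $x\in\partial\Omega$. We measure the size of $u$ and its distance from the shear flows by
\[
Y(r):=r^{-1}\|u\|_r,\qquad X(r):=r^{-1}\min_{b\perp\nu(r)}\|u-(y\cdot\nu(r))\,b\|_r .
\]
By (D1), the minimiser $b(r)$ satisfies $|b(r)|+X(r)\approx Y(r)\lesssim\|\nabla u\|_r$.

\subsection{Decay estimates}

\begin{theorem}\label{thm:decay}
Let $u$ be a local solution in $B_r$, $r\leq R$, with datum $F$. Then, for $0<\theta<1$,
\[
X(\theta r)\leq c_0\theta X(r)+c_\theta\big(\beta(r)Y(r)+\osc_rF\big),
\]
where $c_0$ is independent of $\theta$.
\end{theorem}
\begin{proof}
We scale to $r=1$, rotate to $\nu(1)=e_n$, and write $X,Y,\beta,b$ for the values at $r=1$. By \eqref{replace} we may assume $F=0$. Since $X(\theta)\leq c_\theta Y$, we may also assume that $\beta$ is small in terms of $\theta$. Then $|\nu(\theta)-e_n|\leq c_\theta\beta$ by \eqref{slab}. It therefore suffices to find $b'\perp e_n$ with $|b'|\lesssim Y$ and
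\begin{equation}\label{goal}
\theta^{-1}\|u-y_nb'\|_\theta\leq c_0\theta X+c_\theta\beta Y .
\end{equation}
For $\theta\geq2^{-9}$ we take $b'=b$. Now let $\theta<2^{-9}$.

Choose $\delta\in(C\beta,\theta)$, with $C$ from \eqref{slab}. Put $z:=\delta e_n$ and $S_\rho:=\{|y'|<\rho,\ |y_n|<\delta\}$. For $\rho\in\{2^{-2},2^{-6}\}$ let $\chi(y')$ be a cut-off function supported in $\{|y'|<\rho\}$ and equal to one for $|y'|\leq\rho/2$. Let $g:=\chi\,u(\cdot,\delta)$, and define in $B_{\rho/2}(z)$
\[
h(y):=u(y)-\mathcal Pg(y-z)\ \text{ if }y_n>\delta,\qquad h(y):=0\ \text{ if }y_n\leq\delta .
\]
This field is solenoidal, belongs to $W^{1,2}$, and is force-free in the upper half of the ball. As $u(\cdot,-\delta)=0$, both $\|g\|_{L^2}^2$ and $\int_{S_\rho}|u|^2$ are at most $2\delta\int_{S_\rho}|\nabla u|^2$. Thus \eqref{poisson} gives
\begin{equation}\label{uh}
\int_{B_{\rho/2}(z)}|u-h|^2\lesssim\delta\int_{S_\rho}|\nabla u|^2 .
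\end{equation}

Take first $\rho=2^{-2}$. By Lemma \ref{lem:cacc} the right-hand side of \eqref{uh} is $\lesssim\delta Y^2$. By \eqref{half} we can normalise the pressure $q$ of $h$ so that $T:=\nabla h-qI$ satisfies $|T|\lesssim Y$ in the upper half of $B_{1/16}(z)$. For $\phi\in C_c^\infty(\Omega_{1/16}(z))$ we have
\[
\int_{\{y_n>\delta\}}T:\nabla\phi=-\int T(y',\delta)e_n\cdot\phi(y',\delta)\dd y'=-\int_{S_{1/16}}T(y',\delta)e_n\cdot\partial_n\phi\dd y .
\]
So $u-h$ is a local solution in $B_{1/16}(z)$ with a datum of $L^2$-norm $\lesssim\delta^{1/2}Y$. Since $h=0$ in the slab, Lemma \ref{lem:cacc} yields
\[
\int_{S_{1/64}}|\nabla u|^2\leq\int_{B_{1/32}(z)}|\nabla(u-h)|^2\lesssim\delta Y^2 .
\]

Now take $\rho=2^{-6}$. For the new $h$, estimate \eqref{uh} improves to $\|u-h\|_{L^2(B_{\rho/2}(z))}\lesssim\delta Y$. Applying \eqref{half} to $h-(y_n-\delta)b$, we find $|\nabla^2h|\lesssim X+\delta Y$ in the upper half of $B_{\rho/4}(z)$. The first Taylor polynomial of $h$ at $z$ is $(y_n-\delta)b'$ with $|b'|\lesssim Y$, and $b'_n=\Div h(z)=0$. Hence $|h-y_nb'|\lesssim\theta^2X+\delta Y$ in $\Omega_\theta$. Letting $\delta\downarrow C\beta$ we obtain \eqref{goal}.
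\end{proof}

From now on we fix $\theta\leq1/(16L)$ with $c_0c_\omega\theta^{1-\alpha}\leq\frac12$. Then
\begin{equation}\label{iter}
\frac{X(\theta r)}{\omega(\theta r)}\leq\frac12\frac{X(r)}{\omega(r)}+c\,\frac{\beta(r)Y(r)+\osc_rF}{\omega(r)} .
\end{equation}

\subsection{Campanato estimates}
The regularity of an individual solution is decided by the product $\beta Y$.

\begin{corollary}\label{cor:single}
Let $(u,\pi)$ solve \eqref{stokes} with $F\in\mathcal L^\omega(\Omega)$, and put
\[
N(u):=\sup_{x\in\partial\Omega,\ r\leq R}\frac{\beta(x,r)Y(x,r)}{\omega(r)}.
\]
Then $N(u)\lesssim[\nabla u]_\omega$, and
\[
\sup_{x\in\partial\Omega,\ r\leq R}\frac{X(x,r)}{\omega(r)}+[\nabla u]_\omega+[\pi]_\omega\lesssim N(u)+[F]_\omega .
\]
\end{corollary}
\begin{proof}
Let $[\nabla u]_\omega<\infty$, let $D$ be as in (D2), and put $A:=(\nabla u)_D$. By \eqref{staples} with $q>n$ and Morrey's inequality, $u$ is continuous on $\overline D$ and $|u(y)-Ay|\lesssim r\omega(r)[\nabla u]_\omega$ there. Hence $Y(r)\lesssim|A|+\omega(r)[\nabla u]_\omega$. Moreover, $u=0$ on $\partial\Omega\cap\overline B_r$. Using the direction of the longest row of $A$ as a competitor in the definition of $\beta$, we get $|A|\beta(r)\lesssim\omega(r)[\nabla u]_\omega$. This proves the first claim.

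Let $K:=N(u)+[F]_\omega$. The energy estimate gives $X(r)\lesssim K\omega(r)$ for $\theta R\leq r\leq R$, and \eqref{iter} extends this to all $r\leq R$. Let $z\in\Omega$, let $x$ be a nearest boundary point, and put $d:=|z-x|$. If $2d\leq R$, we apply \eqref{interior} to $u$ minus the shear flow which realises $X(x,2d)$. Otherwise we apply it to $u$. By \eqref{omega} we obtain
\[
\osc_{z,\rho}\nabla u+\osc_{z,\rho}\pi\lesssim K\omega(\rho)\qquad\text{whenever }B_{2\rho}(z)\subset\Omega .
\]
Every other set $\Omega_\rho(z)$ lies in a John domain of diameter $\lesssim\rho$, namely a set $D$ from (D2) or $\Omega$ itself. There we use \eqref{staples} with $q=2$.
\end{proof}

\subsection{The wall shear}
We show next that, near a flat boundary, the shear follows equation \eqref{ode}. Let $r_0\leq R$ and suppose that
\begin{equation}\label{epsflat}
\beta(z,t)\leq\eps\qquad\text{for all }z\in\partial\Omega\cap\overline B_{r_0},\ t\leq r_0 .
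\end{equation}
Put $r_k:=\theta^kr_0$. An index $k$ on $\beta,\nu,P,\omega,b,X,Y$ means evaluation at $r_k$.

\begin{theorem}\label{thm:shear}
Let \eqref{epsflat} hold with $\eps>0$ sufficiently small, and let $u$ be a local solution in $B_{r_0}$ with datum $F$. For arbitrary constant matrices $F_k$ put $f_k:=\|F-F_k\|_{r_k}$ and $Z_k:=X_k+\beta_kY_k+f_k$. Then there are vectors $a_k,g_k\perp\nu_k$ with $|a_k|+X_k\approx Y_k$, $|g_k|\lesssim f_k$ and
\begin{equation}\label{recursion}
|a_{k+1}-U(r_{k+1},r_k)(a_k+g_k)|\lesssim\sqrt\eps\,Z_k .
\end{equation}
Any finitely supported sequence $g_k\perp\nu_k$ is produced by $F_k=0$ and a datum $F=\sum_k\Phi_k$, where $\Phi_k\in C_c^\infty(\{r_{k+1}<|y|<r_k\})$ and $|\Phi_k|+r_k|\nabla\Phi_k|\lesssim|g_k|$. The constants are independent of $\eps$ and $r_0$.
\end{theorem}
\begin{proof}
\emph{Step 1: a functional which measures the shear.} Let $|\nu|=1$, $e\perp\nu$ and $q(y):=(y\cdot\nu)(y\cdot e)|y|^{-n-2}$. This function is harmonic for $y\neq0$ and homogeneous of degree $-n$. Hence $\Div(qy)=0$ and $\Delta(qy)=2\nabla q$. For a smooth function $\eta$ of $|y|$ define
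\[
\Psi[\eta]:=\eta\,q\,y+\eta'\,\frac{(y\cdot\nu)^2}{2|y|^{n+1}}\big((y\cdot\nu)e-(y\cdot e)\nu\big).
\]
The two terms have divergence $\eta'q|y|$ and $-\eta'q|y|$, so $\Psi[\eta]$ is solenoidal. Fix $\zeta\in C_c^\infty([0,2))$ with $\zeta=1$ on $[0,1]$, and let $\zeta_\rho:=\zeta(\cdot/\rho)$. The field $\Theta:=-\Delta\Psi[\zeta_\rho]+2\nabla(\zeta_\rho q)$, computed for $y\ne0$, is smooth, odd and supported in $\{\rho\leq|y|\leq2\rho\}$. It is linear in $e$. We define $A(v;\rho,\nu)\in\nu^\perp$ by
\[
A(v;\rho,\nu)\cdot e:=-\frac2{V_n}\int_{\R^n}v\cdot\Theta\qquad\text{for all }e\perp\nu .
\]
For $\rho\approx1$ this is a bounded linear function of $v\in L^2(B_{2\rho})$, and it depends smoothly on $\nu$. For solenoidal $v\in W^{1,2}$ we have
\begin{equation}\label{Adiff}
\big(A(v;\rho',\nu)-A(v;\rho,\nu)\big)\cdot e=\frac2{V_n}\int\nabla v:\nabla\Psi[\zeta_\rho-\zeta_{\rho'}] .
\end{equation}
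We claim that, for $|\mu|=|e|=1$ and $b\perp\mu$,
\begin{equation}\label{tilt}
A\big((y\cdot\mu)_+b;\rho,\nu\big)\cdot e=b\cdot e+O(|\mu-\nu|^2|b|).
\end{equation}
We may take $\nu=e_n$ and $e=e_1$. If $\mu=e_n$, apply \eqref{Adiff} to $v=(y_n-t)_+b$ with $\rho'<t/2$. As $t\downarrow0$ this gives
\[
A(v;\rho,e_n)\cdot e_1=\frac2{V_n}\int_{\{y_n=t\}}b\cdot\Psi[\zeta_\rho]\dd y'\longrightarrow\frac2{V_n}\int_{\R^{n-1}}\frac{y_1\,(y'\cdot b)}{(1+|y'|^2)^{(n+2)/2}}\dd y'=b_1 ,
\]
because the last integral equals that of $\xi_1(\xi\cdot b)$ over a hemisphere. For general $\mu$, only the odd part $\frac12y\cdot\mu$ of $(y\cdot\mu)_+$ contributes. So the left-hand side of \eqref{tilt} is $b\cdot\mathcal M\mu$ with $\mathcal M:=-V_n^{-1}\int\Theta\otimes y$. Reflections in the coordinate planes show that only the entries $\mathcal M_{1n}$ and $\mathcal M_{n1}$ can be non-zero, and we have just seen that $\mathcal M_{1n}=1$. Thus $b\cdot\mathcal M\mu=b_1\mu_n+\mathcal M_{n1}b_n\mu_1$, which proves \eqref{tilt}.

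\emph{Step 2: a boundary layer.} Fix $k$, scale to $r_k=1$, rotate to $\nu_k=e_n$, and drop the index from $\beta,b,X,Y,f,Z$. We construct a Lipschitz function $\psi$ on $B_{1/2}$ with
\begin{equation}\label{psi}
\psi=y_n\ \text{ outside }\Omega,\qquad\|\psi\|_{W^{1,2}(\Omega_{1/2})}\lesssim\gamma:=\eps^{1/4}\beta^{1/2}.
\end{equation}
If $\beta=0$, take $\psi=\min\{y_n,0\}$. Otherwise let $\delta:=C\beta$, with $C$ from \eqref{slab}, let $h:=\delta/\sqrt\eps\lesssim\sqrt\eps$, and let $d:=\dist(\cdot,\R^n\setminus\Omega)$. Set $\psi:=(y_n-d)\chi(y_n/h)$, where $\chi$ is smooth, $\chi=1$ on $(-\infty,\frac12]$ and $\chi=0$ on $[1,\infty)$.

On $\Omega_{1/2}\cap\{y_n<h\}$ we have $|y_n-d|\leq\delta$. So $\psi$ itself and the term containing $\chi'$ contribute $\lesssim\delta^2/h=\sqrt\eps\,\delta$ to the squared norm. Next, $1_\Omega|e_n-\nabla d|^2=2(1_\Omega-\partial_nd)$ almost everywhere. For almost every $y'$ with $|y'|<\frac12$, and $\bar y:=(y',h)$, it follows that
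\[
\int_{-\delta}^h1_\Omega|e_n-\nabla d|^2\dd y_n=2\big(\ell-d(\bar y)\big),\qquad\ell:=\big|\{s\in(0,h+\delta):\bar y-se_n\in\Omega\}\big| .
\]
Let $z\in\partial\Omega$ be nearest to $\bar y$, so that $|\bar y-z|=d(\bar y)\leq2h$, and let $\mu:=\nu(z,8h)$. The set $\Omega_{8h}(z)$ differs from the upper half of $B_{8h}(z)$ only within $\{|y_n|\leq\delta\}$. Hence $|\mu-e_n|\lesssim\delta/h$, and so $\mu_n\geq1-c\eps$. By \eqref{epsflat} and \eqref{slab} at $z$, every $s$ counted in $\ell$ satisfies $s\mu_n\leq(\bar y-z)\cdot\mu+c\eps h\leq d(\bar y)+c\eps h$. Therefore $\ell-d(\bar y)\lesssim\eps h=\sqrt\eps\,\delta$, and \eqref{psi} follows.

\emph{Step 3: change of scale.} Let $\rho_k:=r_k/(4L)$ and define
\[
\tilde a_k:=A(u;\rho_k,\nu_k),\qquad\hat a:=A(u;\rho_{k+1},\nu_k).
\]
The remainder $u-(y_n)_+b$ has norm $\lesssim X+\beta Y$ in $L^2(B_1)$, and $|\nu_{k+1}-\nu_k|\lesssim\beta$. We use \eqref{tilt} for $(y_n)_+b$ and the smooth dependence on $\nu$ for the remainder. This gives
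\begin{equation}\label{ab}
|\tilde a_k-b|\lesssim X+\beta Y,\qquad\tilde a_{k+1}=P_{k+1}\hat a+O(\beta Z).
\end{equation}

The field $u-(y_n-\psi)b$ vanishes outside $\Omega$. It has the datum $F-F_k-b\otimes\nabla\psi$ and, in $\Omega$, the divergence $b\cdot\nabla\psi$. By Lemma \ref{lem:cacc} and \eqref{psi} we have $\|\nabla u-b\otimes e_n\|_{1/4}\lesssim X+f+\gamma Y$. By (D2) and \eqref{necas} we can normalise the pressure $p$ of $u$ so that
\[
T:=\nabla u-b\otimes e_n+F-F_k-pI\qquad\text{satisfies}\qquad\|T\|_{2\rho_k}\lesssim X+f+\gamma Y .
\]
Let $\eta_k:=\zeta_{\rho_k}-\zeta_{\rho_{k+1}}$, and let $\Psi_k:=\Psi[\eta_k]$ be formed with $\nu_k$ and a unit vector $e\perp\nu_k$. We can write $\Psi_k=y_n\tilde\Psi$ with $\tilde\Psi\in C_c^\infty(B_{2\rho_k})$. Testing $\Div T=0$ with $(y_n-\psi)\tilde\Psi$ gives
\[
\Big|\int_\Omega T:\nabla\Psi_k\Big|=\Big|\int_\Omega T:\nabla(\psi\tilde\Psi)\Big|\lesssim\gamma(X+f+\gamma Y)\lesssim\sqrt\eps\,Z .
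\]
Define $g_k\perp\nu_k$ by
\begin{equation}\label{gk}
g_k\cdot e:=-\frac2{V_n}\int_\Omega(F-F_k):\nabla\Psi_k ,
\end{equation}
so that $|g_k|\lesssim f_k$. By \eqref{Adiff} and $\Div\Psi_k=0$,
\[
(\hat a-\tilde a_k-g_k)\cdot e=\frac2{V_n}\int_\Omega b\cdot\partial_n\Psi_k+O(\sqrt\eps\,Z).
\]
The integral of $\partial_n\Psi_k$ over $H:=\{y_n>0\}$ is zero, so we may replace $1_\Omega$ by $1_\Omega-1_H$. This function is supported in $\{|y_n|\leq C\beta\}$, where
\[
b\cdot\partial_n\Psi_k=\eta_k\,(y\cdot e)(y\cdot b)|y|^{-n-2}+O(\beta|b|).
\]
Polar coordinates, \eqref{M2} and \eqref{ab} now give
\begin{equation}\label{almost}
\tilde a_{k+1}=P_{k+1}\Big(\tilde a_k+g_k-\int_0^\infty\eta_kM\frac{\dd t}t\ \tilde a_k\Big)+O(\sqrt\eps\,Z).
\end{equation}

\emph{Step 4: conclusion.} Put
\[
M_k:=\int_{r_{k+1}}^{r_k}M\frac{\dd t}t,\qquad\Xi_k:=\int_0^{r_k}(1-\zeta_{\rho_k})M\frac{\dd t}t,\qquad a_k:=P_k(I+\Xi_k)\tilde a_k .
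\]
The matrices $M_k$, $\Xi_k$, $\Xi_{k+1}$ and $P_{k+1}-P_k$ are $O(\beta)$. In particular $|a_k-b|\lesssim X+\beta Y$, so $|a_k|+X\approx Y$ for small $\eps$. The integral in \eqref{almost} equals $M_k-\Xi_k+\Xi_{k+1}$. Hence
\[
a_{k+1}=P_{k+1}(I-M_k)(a_k+g_k)+O(\sqrt\eps\,Z).
\]
Now integrate \eqref{ode} over $[r_{k+1},r_k]$, apply $P_{k+1}$, and use $P_{k+1}\nu(t)=O(\beta)$. This shows that $U(r_{k+1},r_k)=P_{k+1}(I-M_k)+O(\beta^2)$ on $\nu_k^\perp$, and \eqref{recursion} follows.

Finally, the ball $B_{\rho_k/4}(\rho_k\nu_k/2)$ lies in $\Omega\cap\{r_{k+1}<|y|<\rho_k\}$. There $\Psi_k=qy$, and $\Psi_j=0$ for $j\neq k$. On this ball the linear map $e\mapsto\nabla(qy)$ is injective. Choosing a dual basis of test functions once, and then rotating and rescaling it, we can prescribe each $g_k$ in \eqref{gk} by a function $\Phi_k$ as claimed.
\end{proof}

\subsection{Convex cones}
At the vertex of a convex cone other than a half space, force-free flows vanish faster than linearly. For $n=3$ the spectral fact behind this goes back to \cite{KMS}.

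\begin{theorem}\label{thm:cone}
Let $K\ne\R^n$ be a non-empty open convex cone with vertex $0$ which is not a half space. Let $v$ be a force-free local solution in $B_1$, with $K$ in place of $\Omega$. Then $\int_{B_1}|v|^2|y|^{-n-2}\dd y<\infty$.
\end{theorem}
\begin{proof}
In this proof constants may depend on $K$ and $v$. The set $G:=K\cap\Sp$ is a Lipschitz domain contained in a hemisphere, and $\overline G\cup-\overline G\neq\Sp$. On $G$, the symbols $\nabla$ and $\Div$ denote the covariant operators, and $\|\cdot\|_{(0)}$, $\|\cdot\|_{(1)}$ are the norms of $L^2(G)$ and $W^{1,2}(G)$. For complex-valued functions $\phi,\tilde\phi$ and tangent fields $w,z$ in $W^{1,2}_0(G)$ consider the bilinear forms
\[
Q(\phi,\tilde\phi):=\int_G\big(\nabla\phi\cdot\nabla\tilde\phi-2n\,\phi\tilde\phi\big),\qquad\mathfrak b(w,z):=\int_G\big(\nabla w:\nabla z+\Div w\Div z-(n-2)\,w\cdot z\big).
\]
They satisfy
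\begin{equation}\label{coercive}
Q(\phi,\bar\phi)\gtrsim\|\phi\|_{(1)}^2\ \text{ if }\int_G\phi=0,\qquad\mathfrak b(w,\bar w)\gtrsim\|w\|_{(1)}^2 .
\end{equation}
For the first bound, extend $\phi$ evenly to $-G$ and by zero to the rest of $\Sp$. The extension contains only spherical harmonics of degree at least two, whose eigenvalues are at least $2n$. Thus $Q(\phi,\bar\phi)\geq0$. In case of equality the extension is a spherical harmonic vanishing on an open set, so $\phi=0$. Coercivity follows by compactness. For the second bound use $|\nabla|w||\leq|\nabla w|$ and the fact that the first Dirichlet eigenvalue of the hemisphere is $n-1$.

\emph{Step 1: the Mellin transform.} We cut off $v$ and correct the divergence in $K\cap\{\frac12<|y|<1\}$. This gives a solenoidal $u\in W^{1,2}_0(K\cap B_1)$ with $u=v$ in $B_{1/2}$. For $\re\lambda<1-\frac n2$ the function
\[
\hat u(\lambda):=\int_0^\infty r^{-\lambda}u(r\,\cdot)\frac{\dd r}r\in W^{1,2}_0(G)
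\]
is holomorphic. We work in the strip $\Sigma:=\{\frac{1-n}2<\re\lambda<1\}$, at first only in its part where $\re\lambda<1-\frac n2$. Write $\hat u=f\xi+w$ with $w$ tangent to $\Sp$. The condition $\Div u=0$ becomes $f=-\Div w/(\lambda+n-1)$. So $w$ lies in the Hilbert space $\mathcal H$ of tangent fields $z\in W_0^{1,2}(G)$ with $\Div z\in W_0^{1,2}(G)$.

For $z\in\mathcal H$ put $g:=-\Div z/(1-\lambda)$ and $\psi:=g\xi+z$. The field $\phi(y):=|y|^{2-n-\lambda}\psi(y/|y|)$ is solenoidal and belongs to $W^{1,2}_{\rm loc}(\R^n)$. Let $\chi\in C_c^\infty(B_{1/2})$ equal one in $B_{1/4}$, and let $p$ be the pressure of $v$. Testing the equation with $\chi\phi$ gives
\begin{equation}\label{ell}
\int\nabla u:\nabla\phi=\int\nabla u:\nabla\big((1-\chi)\phi\big)+\int p\,\nabla\chi\cdot\phi=:\ell_\lambda(\psi).
\end{equation}
Only the region $\frac14\leq|y|\leq1$ enters $\ell_\lambda$. So $\ell_\lambda$ is entire in $\lambda$, and in $\Sigma$
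\[
|\ell_\lambda(\psi)|\lesssim|\psi|_\lambda:=\|\psi\|_{(1)}+|\lambda|\|\psi\|_{(0)} .
\]
In polar coordinates the left-hand side of \eqref{ell} equals
\[
\int_G\Big((\nabla f-w)\cdot(\nabla g-z)+(\nabla w+fI):(\nabla z+gI)-\lambda(\lambda+n-2)(fg+w\cdot z)\Big),
\]
where $I$ is the identity of the tangent space. Put $\tau:=(1-\lambda)(\lambda+n-1)=n-1-\lambda(\lambda+n-2)$. After an integration by parts, this expression becomes
\[
\int_G\Big(\nabla f\cdot\nabla g+\tau fg+2(f\Div z+g\Div w)+\nabla w:\nabla z+(\tau+2-n)\,w\cdot z\Big).
\]
Inserting $f$ and $g$, we arrive at
\begin{equation}\label{pencil}
\tau^{-1}Q(\Div w,\Div z)+\mathfrak b(w,z)+\tau\int_Gw\cdot z=\ell_\lambda(\psi)\qquad\text{for all }z\in\mathcal H .
\end{equation}

\emph{Step 2: continuation.} In $\Sigma$ we have $\re\tau=(1-\re\lambda)(\re\lambda+n-1)+(\operatorname{Im}\lambda)^2>0$. Since $\Div w$ has mean zero, \eqref{coercive} and the Lax--Milgram lemma show that \eqref{pencil} has a unique solution $w\in\mathcal H$ for each $\lambda\in\Sigma$. It depends holomorphically on $\lambda$. This continues $\hat u$ to all of $\Sigma$. We claim that
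\begin{equation}\label{bound}
|\hat u(\lambda)|_\lambda\lesssim1\qquad\text{in }\Sigma .
\end{equation}

Outside any fixed neighbourhood of $\lambda=1$ we have $\re\tau\approx|\tau|\approx1+|\lambda|^2$. Take $z=\bar w$. The real part of the left-hand side of \eqref{pencil} is then $\gtrsim|\hat u|_\lambda^2$, while $|\psi|_\lambda\approx|\hat u|_\lambda$. This gives \eqref{bound} there.

Near $\lambda=1$ we have $|\ell_\lambda(\psi)|\lesssim\|z\|_{(1)}+|\tau|^{-1}\|\Div z\|_{(1)}$. Solving the divergence equation in the Lipschitz domain $G$, we find $w_1\in\mathcal H$ with $\Div w_1=\Div w$ and $\|w_1\|_{(1)}\lesssim\|\Div w\|_{(0)}$. The choices $z=\bar w_1$ and $z=\bar w-\bar w_1$ in \eqref{pencil} give, respectively,
\[
\|\Div w\|_{(1)}\lesssim1+|\tau|\|w\|_{(1)},\qquad\|w-w_1\|_{(1)}\lesssim1+\|w_1\|_{(1)}+|\tau|\|w\|_{(1)} .
\]
Hence $\|w\|_{(1)}+\|\Div w\|_{(1)}\lesssim1$ for small $|\tau|$, and \eqref{bound} is proved.

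In particular, $\|\hat u(\lambda)\|_{(0)}\lesssim(1+|\lambda|)^{-1}$ in $\Sigma$. By Cauchy's theorem, the inverse Mellin transform along any line $\re\lambda=\gamma$ in $\Sigma$ equals $u$. By Plancherel's theorem, $\int|u|^2|y|^{-n-2\gamma}\dd y\lesssim1$ uniformly in $\gamma$. It remains to let $\gamma\uparrow1$.
\end{proof}

\section{The Stokes equations in rough domains}

\subsection{The problem in Lipschitz domains}
For $x\in\partial\Omega$ and $r\leq s\leq R$ we define
\[
\Gamma_x(r,s):=\sup\big\{\|\nabla v\|_{x,r}:\ v\text{ is a force-free local solution in }B_s(x),\ \|\nabla v\|_{x,s}\leq1\big\}.
\]
Clearly,
\begin{equation}\label{sub}
\Gamma(r,s)\leq(s/r)^{n/2},\qquad\Gamma(r,s)\leq\Gamma(r,t)\Gamma(t,s)\quad\text{for }r\leq t\leq s .
\end{equation}

\begin{theorem}\label{thm:lip}
Let $\Omega$ be a bounded weakly Lipschitz domain and let $\omega$ satisfy \eqref{omega}. Then \eqref{aim} holds if and only if \eqref{crit} holds.
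\end{theorem}
\begin{proof}
Fix $x$ and $r\leq R$. Let $s_j:=2^jr$, and let $J$ be the largest index with $s_J\leq R$. By \eqref{sub}, condition \eqref{crit} is equivalent to a uniform bound for
\[
\mathcal Q(r):=\frac{\beta(r)}{\omega(r)}\sum_{j=0}^J\Gamma(r,s_j)\,\omega(s_j).
\]

\emph{Sufficiency.} Let $u$ solve \eqref{stokes}, and let $v_j$ be the force-free solution in $B_{s_j}$ from \eqref{replace}. In $B_r$ we have $u=(u-v_0)+\sum_{j<J}(v_j-v_{j+1})+v_J$. Each difference $v_j-v_{j+1}$ is force-free in $B_{s_j}$, and $\|\nabla(v_j-v_{j+1})\|_{s_j}\lesssim\omega(s_j)[F]_\omega$. The energy estimate gives $\|\nabla v_J\|_{s_J}\lesssim\omega(s_J)[F]_\omega$. Therefore
\begin{equation}\label{potential}
Y(r)\lesssim\|\nabla u\|_r\lesssim[F]_\omega\Big(\omega(r)+\sum_{j=0}^J\Gamma(r,s_j)\,\omega(s_j)\Big).
\end{equation}
If $\mathcal Q$ is bounded, then $N(u)\lesssim[F]_\omega$, and Corollary \ref{cor:single} gives \eqref{aim}.

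\emph{Necessity.} Assume \eqref{aim}. By \eqref{sub} we have $\mathcal Q(r)\lesssim1$ if $J\leq2l$, where $L=2^l$. So let $J>2l$.

\emph{Step 1: the dual problem.} Let $f$ be a vector field with $|f|\leq r^{-n-1}1_{B_{2r}}$. Let $(z,q)$ solve $-\Delta z+\nabla q=f$, $\Div z=0$ in $\Omega$ with $z\in W_0^{1,2}(\Omega)$. Put
\[
e_j:=s_j^{n/2}\|\nabla z\|_{L^2(\{s_j<|y|<s_{j+1}\})}\quad(j<J),\qquad e_J:=s_J^{n/2}\|\nabla z\|_{L^2(\{|y|>s_J\})},\qquad e_{J+1}:=0 .
\]
Testing with $z$ and using Poincar\'e's inequality in $B_{2r}$, we get $e_0+e_1\lesssim1$. We claim that
\begin{equation}\label{dual}
\beta(r)\sum_{j=0}^J\omega(s_j)\,e_j\lesssim\omega(r).
\end{equation}

Let $A$ be a fixed annulus, and let $w\in W^{1,2}(A)$ vanish on a fixed fraction of $A$. Then, for each $\kappa>0$,
\begin{equation}\label{ehrling}
\|w\|_{L^2(A)}\leq\kappa\|\nabla w\|_{L^2(A)}+c_\kappa\sup\Big\{\int\nabla w:\Phi\ :\ \Phi\in C^1_c(A),\ \|\Phi\|_{C^1}\leq1\Big\}.
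\end{equation}
Otherwise Rellich's theorem would produce a sequence of such functions converging in $L^2(A)$ to a non-zero constant, which is impossible.

Let $A_j:=\{s_{j-1}<|y|<s_{j+2}\}$ for $2\leq j<J$. Let $A_J:=\{s_{J-1}<|y|<\lambda s_J\}$ with $\lambda:=4+8\diam\Omega/R$. In these annuli $z$ is force-free. Lemma \ref{lem:cacc} and a covering give $e_j\lesssim s_j^{n/2-1}\|z\|_{L^2(A_j)}$. By (D1) and the rescaled inequality \eqref{ehrling}, for each $\kappa>0$ there are $\Phi_j\in C_c^1(A_j)$ with $|\Phi_j|+s_j|\nabla\Phi_j|\leq1$ and
\[
e_j\leq\kappa(e_{j-1}+e_j+e_{j+1})+c_\kappa\int\nabla z:\Phi_j\qquad(2\leq j\leq J).
\]
We multiply by $\omega(s_j)$, sum, and absorb the terms with $\kappa$ by means of \eqref{omega}. With $F:=\sum_{j=2}^J\omega(s_j)\Phi_j$ this gives
\[
\sum_{j=0}^J\omega(s_j)\,e_j\lesssim\omega(r)+\Big|\int F:\nabla z\Big| .
\]
By \eqref{bumps} we have $[F]_\omega\lesssim1$. So the solution $u$ of \eqref{stokes} satisfies $N(u)\lesssim1$, by \eqref{aim} and Corollary \ref{cor:single}. Moreover,
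\[
\Big|\int F:\nabla z\Big|=\Big|\int\nabla u:\nabla z\Big|=\Big|\int f\cdot u\Big|\lesssim Y(2r).
\]
Since $\beta(r)\leq2\beta(2r)$, claim \eqref{dual} follows.

\emph{Step 2: reciprocity.} Let $2l<j\leq J$, and let $(v,p)$ be a force-free local solution in $B_{s_j}$ with $\|\nabla v\|_{s_j}\leq1$. Put $\rho:=s_j/L$, and let $\eta\in C_c^\infty(B_{2\rho})$ equal one in $B_\rho$, with $|\nabla\eta|\lesssim1/\rho$. We test the equation for $z$ with $\eta v$ and the equation for $v$ with $\eta z$, and subtract:
\[
\int f\cdot v=\int(\nabla z-qI):(v\otimes\nabla\eta)-\int(\nabla v-pI):(z\otimes\nabla\eta).
\]
Constants may be added to $p$ and $q$. We estimate both pressures by \eqref{necas} on the set $D'$ which (D2) provides for the radius $\rho$. It lies in $\{s_{j-2l}\leq|y|<s_j\}$, where $f=0$. Together with Poincar\'e's inequality this gives
\begin{equation}\label{recip}
\Big|\int f\cdot v\Big|\lesssim e_{j-2l}+\dots+e_{j-1}.
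\end{equation}

\emph{Step 3: conclusion.} Let $\kappa>0$. We apply Lemma \ref{lem:cacc} and expand $v$ in Neumann eigenfunctions of the Laplacian in $B_{2r}$. This gives fields $f^1,\dots,f^m$ as in Step 1, independent of $v$, such that
\[
\|\nabla v\|_r\leq\kappa\|\nabla v\|_{2r}+c_\kappa\sum_{i=1}^m\Big|\int f^i\cdot v\Big| .
\]
By scaling, $m$ and $c_\kappa$ do not depend on $r$. We insert \eqref{recip} for each $f^i$ and take the supremum over $v$. Then we multiply by $\beta(r)\omega(s_j)/\omega(r)$ and sum over $j>2l$, using \eqref{dual}. The terms of $\mathcal Q(r)$ with $j\leq2l$ are bounded by \eqref{sub}. We obtain $\mathcal Q(r)\leq4c_\omega\kappa\,\mathcal Q(2r)+c'_\kappa$. With $\kappa=1/(8c_\omega)$, iteration shows that $\mathcal Q$ is uniformly bounded.
\end{proof}

\begin{remark}
Since $\omega(s)\geq\omega(r)$ in \eqref{crit}, estimate \eqref{aim} for any one weight implies \eqref{aim} in $\mathrm{BMO}$.
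\end{remark}

\subsection{The problem in asymptotically flat domains}
We call a bounded weakly Lipschitz domain \emph{asymptotically flat} if $\sup_x\beta(x,r)\to0$ as $r\to0$. Every bounded $C^1$-domain has this property. We take $R$ so small that $\beta(x,r)\leq\beta_*$ for $r\leq R$. Then the propagator $U_x$ of \eqref{ode} is defined on $(0,R]$.

\begin{theorem}\label{thm:flat}
Let $\Omega$ be asymptotically flat and let $\omega$ satisfy \eqref{omega}. Then \eqref{aim} holds if and only if
\begin{equation}\label{geo}
\mathcal K:=\sup_{x\in\partial\Omega,\ 0<r<R}\ \frac{\beta(x,r)}{\omega(r)}\int_r^R|U_x(r,s)|\,\omega(s)\frac{\dd s}s<\infty .
\end{equation}
\end{theorem}
\begin{proof}
Given $\eps>0$, we choose $r_0\leq\theta R$ such that \eqref{epsflat} holds at every boundary point. By \eqref{norm} and \eqref{M2},
\begin{equation}\label{slow}
|U(t,s)|\leq e^{c|\log(t/s)|}\ \text{ for }t,s\leq R,\qquad|U(t,s)|\leq e^{c\eps|\log(t/s)|}\ \text{ for }t,s\leq r_0 .
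\end{equation}
This allows us to pass between integrals and sums over the radii $r_k$. It also shows that \eqref{recursion} can be summed to
\begin{equation}\label{duhamel}
a_m=U(r_m,r_0)a_0+\sum_{k<m}U(r_m,r_k)(g_k+\tilde g_k),\qquad|\tilde g_k|\lesssim\sqrt\eps\,Z_k .
\end{equation}
Below, constants $c'$ may depend on $r_0$, while all other constants do not.

\emph{Sufficiency.} Let $[F]_\omega\leq1$, and choose $F_k$ with $f_k\leq\omega_k$. Put $N_m:=\max_{k\leq m}\beta_kY_k/\omega_k$, which is finite. The energy estimate gives $Y_0\leq c'\omega_0$. By \eqref{iter} we then have $Z_k\leq(c'+cN_m)\omega_k$ for $k\leq m$. So \eqref{duhamel} and \eqref{geo} yield
\[
\beta_m|a_m|\leq(c'+c\sqrt\eps N_m)\,\beta_m\sum_{k\leq m}|U(r_m,r_k)|\,\omega_k\lesssim(c'+c\sqrt\eps N_m)(\mathcal K+1)\,\omega_m .
\]
Since $\beta_mY_m\lesssim\beta_m|a_m|+\eps X_m$ and $N_m$ is non-decreasing, it follows that
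\[
N_m\leq(\mathcal K+1)(c'+c\sqrt\eps N_m).
\]
Fix $\eps$ with $c\sqrt\eps(\mathcal K+1)\leq\frac12$. Then $N_m$ is bounded uniformly in $m$ and $x$. For $r_{m+1}<r\leq r_m$ we have $\beta(r)Y(r)/\omega(r)\lesssim N_m$, and for $r\geq r_0$ we use the energy estimate. Thus $N(u)$ is bounded independently of $F$, and Corollary \ref{cor:single} gives \eqref{aim}.

\emph{Necessity.} Let $k_0$ be an integer to be chosen, let $m>k_0$, and let $e\perp\nu_m$ be a unit vector. Put $d_k:=U(r_m,r_k)^\top e\neq0$. By Theorem \ref{thm:shear} we can choose $F$, with $F_k=0$, such that
\[
g_k=\omega_k\,d_k/|d_k|\ \text{ for }k_0\leq k<m,\qquad g_k=0\ \text{ otherwise}.
\]
Then $f_k\lesssim\omega_k$, and $[F]_\omega\lesssim1$ by \eqref{bumps}. For the solution of \eqref{stokes}, estimate \eqref{aim} and Corollary \ref{cor:single} give $Z_k\lesssim\omega_k$. Moreover,
\[
|a_0|\lesssim Y_0\lesssim r_0^{-n/2}\|F\|_{L^2}\lesssim\theta^{k_0n/2}\omega_{k_0}.
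\]
If $\eps$ is small in terms of $k_0$, then $|d_k|\leq2|d_{k_0}|$ for $k\leq k_0$ by \eqref{slow}. Multiplying \eqref{duhamel} by $e$, we get
\[
a_m\cdot e\geq(1-c\sqrt\eps)\sum_{k=k_0}^{m-1}\omega_k|d_k|-\big(c\,\theta^{k_0n/2}+c_{k_0}\sqrt\eps\big)\,\omega_{k_0}|d_{k_0}| .
\]
We fix first $k_0$ and then $\eps$ so that the right-hand side is at least half of the sum. Since $\beta_m|a_m|\lesssim Z_m\lesssim\omega_m$, summation over an orthonormal basis of vectors $e$ gives
\[
\beta_m\sum_{k=k_0}^{m-1}|U(r_m,r_k)|\,\omega_k\lesssim\omega_m ,
\]
uniformly in $m$ and $x$. As $r_0$ and $k_0$ are now fixed, \eqref{slow} and the monotonicity of $r\beta(r)$ turn this into \eqref{geo}.
\end{proof}

\begin{corollary}\label{cor:sharp}
Let $\omega$ satisfy \eqref{omega}, and let $\sigma$ and $\delta_n$ be as in \eqref{sigma} and \eqref{threshold}.
\begin{itemize}
\item[(a)] A bounded weakly Lipschitz domain satisfies \eqref{aim} if \eqref{threshold} holds. For a Dini weight, $\beta(x,r)\lesssim\omega(r)$ suffices.
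\item[(b)] If $\omega$ is not a Dini weight, there is a bounded $C^1$-domain in which \eqref{aim} fails although $\beta(x,r)\leq\delta_n\sigma(r)$ for all $x\in\partial\Omega$ and all small $r$.
\item[(c)] If $\omega(r)=r^\alpha$, an asymptotically flat domain satisfies \eqref{aim} if and only if $\beta(x,r)\lesssim r^\alpha$.
\end{itemize}
\end{corollary}
\begin{proof}
(a) We have $\sigma(r)\leq1/\log(1/r)$, and Dini weights tend to zero. So in both cases the domain is asymptotically flat. For unit vectors $e$ and $\mu$,
\begin{equation}\label{band}
\frac2{V_n}\int_{\{0<\xi\cdot\mu<h\}}(\xi\cdot e)^2\dd\xi=\frac h{\delta_n}\big(1-(e\cdot\mu)^2\big)+O(h^2).
\end{equation}
Take the optimal half space in \eqref{M2}. Then $1_H-1_\Omega$ takes values in $[0,1]$ on one band of width $\beta(t)$, takes values in $[-1,0]$ on the opposite band, and vanishes elsewhere. Hence $|M(t)|\leq\beta(t)/\delta_n+O(\beta(t)^2)$ in the operator norm.

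Under \eqref{threshold} there is thus $\gamma\in(0,1)$ with $|M(t)|\leq\gamma\sigma(t)$ for small $t$. Since $\sigma(t)/t=-(\log\overline\omega)'(t)$, identity \eqref{norm} gives $|U(r,s)|\lesssim(\overline\omega(r)/\overline\omega(s))^\gamma$. The integral in \eqref{geo} is then $\lesssim\overline\omega(r)/(1-\gamma)$, so $\mathcal K<\infty$. If $\omega$ is a Dini weight and $\beta\lesssim\omega$, then $U$ is bounded, and again $\mathcal K<\infty$.

(b) The function $\sigma$ is non-decreasing. For $r\leq t\leq\frac12$ we have $\overline\omega(r)\leq(1+\log_2(t/r))\,\overline\omega(t)$. With \eqref{omega} this shows that $\sigma(t)/t\leq c\,\sigma(r)/r$, where $c$ depends only on $\omega$, and that $r=o(\sigma(r))$. For a small $\lambda\in(0,\frac18)$ put
\[
\tilde\sigma(t):=\int_1^2\sigma(\lambda ts)\dd s,\qquad\varphi(y'):=-\delta_n\int_0^{|y'|}\tilde\sigma(t)\dd t .
\]
Then $|\nabla\varphi(y')|\leq\delta_n\sigma(2\lambda|y'|)$ and $|\nabla^2\varphi(y')|\leq c_n\sigma(2\lambda|y'|)/|y'|$. Let $\Omega$ be a bounded domain which equals $\{y_n>\varphi(y')\}$ near $0$ and is of class $C^{1,1}$ away from $0$. It is a $C^1$-domain.

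Let $r$ be small and let $x\in\partial\Omega$ be near $0$. If $4\lambda|x'|\leq r$, the bound for $\nabla\varphi$ gives $\beta(x,r)\leq\delta_n\sigma(r)$. Otherwise the bound for $\nabla^2\varphi$ gives
\[
\beta(x,r)\leq c\,r\,\sigma(4\lambda|x'|)/|x'|\leq c\,\lambda\,\sigma(r)
\]
with $c$ independent of $\lambda$. We fix $\lambda$ with $c\lambda\leq\delta_n$. Away from $0$ we have $\beta(x,r)\lesssim r=o(\sigma(r))$. So $\beta$ satisfies the asserted bound.

At $x=0$ we have $\nu=e_n$. The section of $\Omega$ by the sphere of radius $t$ corresponds to the set $\{\xi_n>-h(t)\}$, where $h(t)=\delta_n\bar\sigma(t)+O(\sigma(t)^2)$ and $\bar\sigma(t):=\frac1t\int_0^t\tilde\sigma\approx\sigma(t)$. By symmetry and \eqref{band},
\[
M(t)=-\big(\bar\sigma(t)+O(\sigma(t)^2)\big)I\qquad\text{on }e_n^\perp .
\]
In particular $\beta(0,t)\gtrsim\sigma(t)$. Now $\int_0^R\sigma^2\frac{\dd t}t<\infty$. Also $|\int_r^s(\sigma(\kappa t)-\sigma(t))\frac{\dd t}t|\lesssim|\log\kappa|$ for $0<\kappa<1$, and averaging in $\kappa$ gives $\int_r^s(\bar\sigma-\sigma)\frac{\dd t}t=O(1)$. Hence $|U_0(r,s)|\approx\overline\omega(r)/\overline\omega(s)$. At $x=0$ the expression in \eqref{geo} is therefore $\gtrsim\log(\overline\omega(r)/\overline\omega(R))$, which is unbounded.

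(c) Sufficiency is contained in (a). Conversely, $M\to0$ uniformly as $t\to0$, so $|U(r,s)|\gtrsim(r/s)^{\alpha/2}$ by \eqref{norm}. The part $s\in[R/2,R]$ of the integral in \eqref{geo} gives $\beta\lesssim r^{\alpha/2}$. Then $|U|\approx1$ by \eqref{norm}, and a second use of \eqref{geo} gives $\beta\lesssim r^\alpha$.
\end{proof}

\begin{remark}
If the gradients of the charts have $\mathcal L^\sigma$-semi-norm at most $\delta$, then $\beta\leq c\,\delta\sigma$ by the inequalities of John--Nirenberg and Morrey. So (a) contains \cite[Theorems 4.1 and 4.2]{Br}. The converse fails by more than a constant. Take $\omega=1$ and the $C^1$-chart $\varphi(y')=\sum_{k\geq1}2^{-k}k^{-5/4}\cos(2^ky_1)$. Then $\beta(x,r)\lesssim|\log r|^{-5/4}=o(\sigma(r))$, while the mean oscillation of $\nabla\varphi$ at scale $r$ is of order $|\log r|^{-3/4}$. Thus $\nabla\varphi\notin\mathcal L^\sigma$.

The condition in (c) says that $\partial\Omega$ is of class $C^{1,\alpha}$, see \cite[Proposition 9.1]{DKT}.
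\end{remark}

\subsection{The problem in convex domains}

\begin{theorem}\label{thm:convex}
Let $\Omega\subset\R^n$, $n\geq2$, be a bounded convex domain. Then the solution of \eqref{stokes} satisfies
\[
[\nabla u]_{\mathrm{BMO}(\Omega)}+[\pi]_{\mathrm{BMO}(\Omega)}\lesssim[F]_{\mathrm{BMO}(\Omega)} .
\]
If $\omega$ is a Dini weight satisfying \eqref{omega}, then $\|\nabla u\|_{L^\infty(\Omega)}\lesssim[F]_\omega$.
\end{theorem}
\begin{proof}
We first note that, for $x\in\partial\Omega$ and $s\leq R$,
\begin{equation}\label{mono}
\beta(z,t)\lesssim\beta(x,s)\qquad\text{for }z\in\partial\Omega\cap\overline B_{s/8}(x),\ t\leq s/8 .
\end{equation}
Only small $\beta(x,s)$ needs an argument. In that case the boundary is, over the disc of radius $s/2$ in the optimal plane, the graph of a convex function of modulus at most $s\beta(x,s)$. Its Lipschitz constant on the disc of radius $s/4$ is at most $8\beta(x,s)$. This gives \eqref{mono}, and in particular $\beta(x,t)\lesssim\beta(x,s)$ for all $t\leq s$.

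We shall prove that there is $c>0$ with
\begin{equation}\label{gamma}
\Gamma_x(r,s)\lesssim\exp\Big(-c\int_r^s\beta(x,t)\frac{\dd t}t\Big)\qquad(r\leq s\leq R).
\end{equation}

\emph{Step 1: flat scales.} We find $\eps_1>0$ such that \eqref{gamma} holds if $\beta(s)\leq\eps_1$. By \eqref{mono}, condition \eqref{epsflat} then holds with $r_0=s/8$ and $\eps=C\eps_1$. By convexity $\Omega\cap(-\Omega)=\emptyset$, so \eqref{M} can be written as
\[
M(t)=\frac1{V_n}\int_{\{\xi\in\Sp:\ t\xi\notin\Omega,\ -t\xi\notin\Omega\}}\xi\otimes\xi\dd\xi .
\]
We claim that, for $t\leq r_0$,
\begin{equation}\label{dissip}
e\cdot M(t)e\gtrsim\beta(t/4)\,|e|^2\qquad\text{for }e\perp\nu(t).
\end{equation}
Choose coordinates with $\Omega\subset\{y_n>0\}$. Then $|\nu(t)-e_n|\lesssim\eps$ by \eqref{slab}. Let $h:=\beta(t/4)/4$, which we may assume to be positive. There is $z\in\partial\Omega\cap\overline B_{t/4}$ with $z_n\geq ht$. By \eqref{slab} the vertical line through $z$ meets $\Omega$ above $z$, so by convexity it does not meet $\Omega$ below $z$. Thus $z'$ does not lie in the projection of $\Omega\cap\{y_n<ht\}$ to $\R^{n-1}$. This projection is convex, so it lies in $\{y'\cdot\mu\leq t/4\}$ for some unit vector $\mu\in\R^{n-1}$. Consequently $\pm t\xi\notin\Omega$ whenever $\xi'\cdot\mu>\frac14$ and $0<\xi_n<h$. Since $e$ is almost horizontal, integration over these $\xi$ gives \eqref{dissip}.

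By \eqref{norm}, \eqref{dissip} and $\theta\leq\frac18$ we have $|U(r_{k+1},r_k)|\leq1-c_1\beta_{k+1}$ with $c_1>0$. For a force-free local solution in $B_s$ and small $\eps$, Theorems \ref{thm:shear} and \ref{thm:decay} give
\[
|a_{k+1}|\leq(1-c_1\beta_{k+1})|a_k|+c_2\sqrt\eps\,(X_k+\beta_k|a_k|),\qquad X_{k+1}\leq\tfrac23X_k+c_2\beta_k|a_k| .
\]
So $E_k:=|a_k|+6c_2\sqrt\eps X_k$ satisfies $E_{k+1}\leq(1-c_1\beta_{k+1}+c_3\sqrt\eps\,\beta_k)E_k$. Fix $\eps_1$ such that $c_3\sqrt\eps\leq c_1/2$. Then $E_k\approx Y_k$, and
\[
Y_m\lesssim Y_0\exp\Big(-\frac{c_1}2\sum_{k\leq m}\beta_k\Big).
\]
Lemma \ref{lem:cacc}, Poincar\'e's inequality and \eqref{sub} turn this into \eqref{gamma}.

\emph{Step 2: almost conical scales.} By convexity, the density $\vartheta(t):=|\Omega_t(x)|/|B_t|\in(0,1)$ is non-increasing in $t$. We claim that there is an integer $N\geq2$ with the following property. Let $x\in\partial\Omega$ and $t\leq R$ satisfy
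\[
\beta(x,t/2)\geq\eps_1,\qquad\vartheta(t/N)-\vartheta(t)\leq1/N,
\]
and let $v$ be a force-free local solution in $B_t(x)$. Then $\|\nabla v\|_{x,t'}\leq\frac12\|\nabla v\|_{x,t}$ for some $t'\in[t/N,t/2]$.

Suppose that $x_N,t_N,v_N$ are counterexamples. We rescale to $x_N=0$, $t_N=1$ and $\|\nabla v_N\|_{L^2(B_1)}=1$. By Blaschke's selection theorem and (D1), a subsequence of the rescaled domains converges locally, together with their boundaries, to a non-empty open convex set with $0$ on its boundary. The density of this set is constant on $(0,1]$. So in $B_1$ it coincides with a convex cone $K$. Because $\beta(x_N,t_N/2)\geq\eps_1$, the cone is not a half space.

A subsequence of $v_N$ converges weakly in $W^{1,2}(B_1)$ and strongly in $L^2(B_1)$ to a solenoidal field $v$ vanishing outside $K$. Testing with solenoidal fields in $C_c^\infty(K\cap B_1)$ shows that $v$ is force-free. The constant in Lemma \ref{lem:cacc} is invariant under the rescaling. So for each $\rho\leq\frac12$
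\[
\tfrac14\leq\liminf_{N\to\infty}\rho^{-n}\int_{B_\rho}|\nabla v_N|^2\lesssim\rho^{-n-2}\int_{B_{2\rho}}|v|^2 .
\]
By Theorem \ref{thm:cone} the right-hand side tends to zero with $\rho$. This contradiction proves the claim.

\emph{Step 3: proof of \eqref{gamma}.} Suppose first that $\beta>\eps_1$ on $[r,s]$, and let $v$ be force-free in $B_s$. We start at $t=s$ and repeat the following as long as $t\geq Nr$. If $\vartheta(t/N)-\vartheta(t)\leq1/N$, we pass to the radius $t'$ from Step 2, which at least halves $\|\nabla v\|_t$. Otherwise we pass to $t/N$, which multiplies it by at most $N^{n/2}$. Since $\vartheta$ is monotone and bounded by one, the second case occurs at most $N$ times. There are at least $\log_N(s/r)-1$ steps. Hence $\Gamma(r,s)\lesssim(r/s)^{\log_N2}$, which implies \eqref{gamma} because $\beta\leq1$.

In the remaining case, choose $t\in[r,s]$ with $\beta(t)\leq\eps_1$ and $\beta>\eps_1$ on the possibly empty interval $[2t,s]$. We apply Step 1 on $[r,t]$ and the previous bound on $[2t,s]$, and combine them by \eqref{sub}. This proves \eqref{gamma}.

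\emph{Step 4: conclusion.} Since $\beta(t)\gtrsim\beta(r)$ for $t\geq r$, estimate \eqref{gamma} gives $\Gamma(r,s)\lesssim(r/s)^{c\beta(r)}$ with a new $c>0$. Therefore
\[
\beta(r)\int_r^R\Gamma(r,s)\frac{\dd s}s\lesssim\frac1c .
\]
This is \eqref{crit} for $\omega=1$, and Theorem \ref{thm:lip} gives the $\mathrm{BMO}$-estimate.

Finally, let $\omega$ be a Dini weight. Since $\Gamma\lesssim1$, estimate \eqref{potential} gives $Y(x,r)\lesssim[F]_\omega$ for all $x\in\partial\Omega$ and $r\leq R$. Together with the energy estimate, this yields $d^{-1}\|u\|_{z,d}\lesssim[F]_\omega$ for every $z\in\Omega$ and $d=\dist(z,\partial\Omega)$. By Lemma \ref{lem:cacc}, the mean of $\nabla u$ over $B_{d/2}(z)$ obeys the same bound. Summing \eqref{interior} over $\rho=2^{-j}d$, $j\geq1$, gives $|\nabla u(z)|\lesssim[F]_\omega$ at every Lebesgue point $z$.
\end{proof}

\end{document}
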